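\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black,linkcolor=black]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}\newtheorem{defin}{Definition}
\theoremstyle{remark}\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand\bR{{\mathbb R}}\newcommand\bT{{\mathbb T}}\newcommand\bZ{{\mathbb Z}}
\newcommand\cC{{\mathcal C}}\newcommand\cL{{\mathcal L}}\newcommand\cG{{\mathcal G}}
\newcommand{\norm}[1]{\lVert{#1}\rVert}
\newcommand{\abs}[1]{\lvert{#1}\rvert}

\title[Exponentially mixing Hamiltonian maps]{Exponential mixing for an open set of Hamiltonian diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On every standard symplectic torus of dimension at least $40$ we construct a nonempty $C^\infty$-open set of Hamiltonian diffeomorphisms which are Bernoulli and have exponential decay of correlations. In particular, the flow of a time-periodic trigonometric polynomial Hamiltonian can mix exponentially fast, and keep doing so under all small smooth perturbations of the Hamiltonian.
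\end{abstract}

\maketitle

\section{Introduction}
How fast can a smooth Hamiltonian system mix a closed phase space? An autonomous one does not mix it at all, because energy is conserved. The first case of interest is thus a Hamiltonian depending periodically on time, whose period map is called a Hamiltonian diffeomorphism. The classical exponentially mixing symplectic maps, such as hyperbolic toral automorphisms, are not of this kind, since they are not isotopic to the identity.

In dimension two the question is essentially that of finding a smooth time-periodic incompressible flow which mixes exponentially, see \cite{EZ,ELM}. Exponential rates are known for velocity fields that are only Lipschitz \cite{ELM,MSW} and for fields that are random in time \cite{BCG,DD}. There are smooth area-preserving Bernoulli maps on all surfaces \cite{K79}, examples of finite smoothness with polynomial rates \cite{PSS}, and smooth mixing pseudo-rotations \cite{PR}. In dimension three, Jiang and Zhang \cite{JZ} have recently found a smooth autonomous exponentially mixing flow on $\bT^3$. Its powers give examples on $\bT^{3k}$, but an ergodic autonomous flow cannot be Hamiltonian. As far as we know, the literature contains no smooth exponentially mixing Hamiltonian diffeomorphism of any closed symplectic manifold. Nor does it contain a stably ergodic one. Stably ergodic symplectic maps such as those of \cite{BC,Ob} act nontrivially on homology, while for autonomous Hamiltonians KAM theory makes non-ergodicity of energy levels generic \cite{MM}.

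We show that in high dimension both kinds of example exist, and that one map can have both properties. Our argument does not reach low dimensions. In particular, it does not settle the two-dimensional problem.

The maps alternate large linear shears, whose product is the identity, with nonlinear Hamiltonian maps. The nonlinear maps pass one expanding direction from each linear shear to the next. The derivative of a periodic function has mean zero, so any single way of passing it on must fail somewhere. We use several coordinates in parallel and arrange that they never all fail together. The other directions are not uniformly hyperbolic, but along the expanding curves we can bound the frequency of the times at which they are far from hyperbolic. The theory of Buzzi, Crovisier and Sarig \cite{BCS} turns this bound into a mixing rate.

Several ideas come from elsewhere. Producing invariant cones by inserting a transverse map between long hyperbolic stretches is the method of \cite{BGHP}. Lemma~\ref{lem:lusin} is in the spirit of Alberti's Lusin-type theorem for gradients \cite{Al}. Using a strong unstable direction as a source of noise for the remaining ones is the mechanism of Berger and Carrasco \cite{BC}; see also \cite{BXY}. Reparametrizing curves lifted to a projective bundle is a technique used by Burguet \cite{Bu}, and our drift estimate is modelled on the growth lemmas for billiards \cite{CM}. Carrasco, Obata, Saghin and Yang \cite{COSY} have already deduced exponential mixing of SRB measures from \cite{BCS}, for diffeomorphisms that are expanding on average.

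Section~\ref{sec:prelim} contains the main result (Theorem~\ref{thm:main}) and the results that we quote. The maps are built in Section~\ref{sec:maps}. Section~\ref{sec:growth} contains the main estimate, on the recovery of hyperbolicity along curves. Ergodicity is proved in Section~\ref{sec:erg} and the rate of mixing in Section~\ref{sec:mix}.

\begin{rem}[Notation]
The maps depend on a large parameter $K$ and on a tuple $g$ of diffeomorphisms ranging in a fixed neighbourhood. The letters $c,C$ denote positive constants, independent of $K$ and $g$, which may change from line to line. Every requirement that $K$ be large is uniform in $g$.
\end{rem}

\section{Preliminaries and results}\label{sec:prelim}
Let $M=\bT^{2n}=\bR^{2n}/\bZ^{2n}$, with points $z=(x,y)$, symplectic form $\omega=\sum dx_i\wedge dy_i$ and Lebesgue measure $\mu$.

\begin{thm}\label{thm:main}
Let $n\ge20$. There are a real-analytic Hamiltonian diffeomorphism $F_*$ of $M$ and an integer $r$ such that every $C^\infty$ symplectic diffeomorphism $F$ sufficiently $C^{r+1}$-close to $F_*$ has the following properties.
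\begin{enumerate}
\item The system $(F,\mu)$ is Bernoulli and has no zero Lyapunov exponent.
\item For each $\alpha\in(0,1]$ there are $C_\alpha>0$ and $\theta_\alpha\in(0,1)$ such that, for all $\Phi,\Psi\in C^\alpha(M)$ and $m\ge0$,
\[
\Big|\int\Phi\cdot\Psi\circ F^m\,d\mu-\int\Phi\,d\mu\int\Psi\,d\mu\Big|
\le C_\alpha\theta_\alpha^m\norm{\Phi}_{C^\alpha}\norm{\Psi}_{C^\alpha}.
\]
\item H\"older observables satisfy the almost sure invariance principle.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:flow}
Let $n\ge20$. There is a nonempty open set of time-periodic Hamiltonians in $C^\infty(\bT^1\times M)$, which therefore contains trigonometric polynomials, whose flows $\phi^t$ have the following property. There are $A,a>0$ such that, for all $\rho\in H^1(M)$ of mean zero and all $t\ge0$,
\[
\norm{\rho\circ(\phi^t)^{-1}}_{H^{-1}}\le Ae^{-at}\norm{\rho}_{H^1}.
\]
\end{cor}

We now state the main external results that we use. Let $F$ be a $C^\infty$ diffeomorphism preserving $\mu$. A point is called \emph{hyperbolic} if it is Lyapunov regular with no zero exponent. We write $E^\pm(z)$ for its unstable and stable spaces and $W^\pm(z)$ for the corresponding Pesin manifolds. For an ergodic measure $\nu$, with Lyapunov exponents $\lambda_1\ge\lambda_2\ge\cdots$, put
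\[
P(\nu)=h_\nu(F)-\sum_{\lambda_i>0}\lambda_i .
\]
Ruelle's inequality says that $P(\nu)\le0$. Together with Pesin's formula \cite{Pe}, it gives $P(\nu)=0$ for almost every ergodic component $\nu$ of $\mu$.

\smallskip\noindent\textbf{(A) Reparametrization} \cite{Yo,Gr}. Let $w:[0,1]\to\bR^D$ have its derivatives of orders $1,\dots,r$ bounded by $R\ge1$. Then $\{\abs w\le1\}$ is covered by the images of at most $C(r,D)R^{1/r}$ maps $\theta:[0,1]\to[0,1]$ such that the derivatives of orders $1,\dots,r$ of $\theta$ and of $w\circ\theta$ are bounded by $1$.

\smallskip\noindent\textbf{(B) Entropy and dimension} \cite{LY}. Let $\nu$ be ergodic, with $\lambda_1$ positive and simple. The conditional measures of $\nu$ on the unstable curves associated with $\lambda_1$ have an almost everywhere constant pointwise dimension $d^u(\nu)$, and
\[
P(\nu)\le-\lambda_1(1-d^u(\nu)).
\]

\noindent\textbf{(C) Ergodicity} \cite[Theorem A]{HHTU}. Let $p$ be a hyperbolic periodic point. Suppose that, for $\mu$-almost every $z$, the manifold $W^+(z)$ has a transverse intersection with $W^-(p)$, and $W^-(z)$ has one with $W^+(p)$. Then $\mu$ is ergodic.

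\smallskip\noindent\textbf{(D) Strong positive recurrence} \cite[Theorem G]{BCS}. A set $\Lambda$ of hyperbolic points is a \emph{$(\chi,\varepsilon)$-Pesin block} if there is $R$ such that, for $z\in\Lambda$, $m\in\bZ$ and $j\ge0$,
\[
\norm{DF^{j}|_{E^-(F^mz)}},\ \norm{DF^{-j}|_{E^+(F^mz)}}\le Re^{-\chi j+\varepsilon\abs m}.
\]
Assume that $\mu$ is hyperbolic and mixing. Assume also that there is $\chi>0$ such that, for every $\varepsilon>0$, there are a Borel $(\chi,\varepsilon)$-Pesin block $\Lambda$ and $\beta>0$ with
\begin{equation}\label{eq:spr}
\nu(\Lambda)\ge\tfrac12\quad\text{for every ergodic $\nu$ with }P(\nu)>-\beta .
\end{equation}
Then conclusions (2) and (3) of Theorem~\ref{thm:main} hold.

Indeed, $\mu$ is carried by one Borel homoclinic class in the sense of \cite{BCS}. On that class the geometric potential $-\log\abs{\det DF|_{E^+}}$, to which the cited theorem applies, has top pressure $0$ and has $\mu$ as an equilibrium measure. Condition \eqref{eq:spr} gives strong positive recurrence for this potential, and mixing forces the period of the class to be one.

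\section{The maps}\label{sec:maps}
Divide the coordinates into four symplectic blocks $(x^s,y^s)\in\bT^{n_s}\times\bT^{n_s}$, $s\in\bZ/4\bZ$, with
\[
n_1=n_3=3,\qquad n_0=7,\qquad n_2=n-13\ge7 .
\]

\subsection{The linear shears}
Let $K$ be a large perfect square. We define integer symplectic matrices $B_t$, periodic in $t\in\bZ$ with period $8$. Put $\sigma_t=1$ for $1\le t\le4$ and $\sigma_t=-1$ for $5\le t\le8$. On block $s$ the matrix $B_t$ acts by
\[
(x^s,y^s)\mapsto
\begin{cases}
(x^s,\ y^s+\sigma_tKx^s)&\text{if }s\equiv t,\\
(x^s+\sqrt K\,y^s,\ y^s)&\text{if }s\equiv t\pm1,\\
(x^s-2\sqrt K\,y^s,\ y^s)&\text{if }s\equiv t+2 .
\end{cases}
\]
In the product $B_8\cdots B_1$, each block undergoes two opposite shears of the first type. The three shears between them cancel, so these two cancel, and then so do the remaining three. Hence $B_8\cdots B_1=I$.

Let $\cL_t$ be the Lagrangian plane spanned by the $y^t$-directions and the $x^s$-directions with $s\not\equiv t$. Let $T_t\subset M$ be the corresponding subtorus and $\pi_t$ the orthogonal projection onto $\cL_t^\perp$. Then $B_t=I+N_t$, where $N_t$ has range and kernel $\cL_t$, and
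\begin{equation}\label{eq:N}
\sqrt K\,\abs{\pi_tw}\le\abs{N_tw}\le K\abs{\pi_tw}.
\end{equation}

Given an $8$-periodic sequence $g=(g_t)$ of smooth symplectic diffeomorphisms, set
\begin{equation}\label{eq:F}
f_t=B_{t+1}\circ g_t,\qquad f^t=f_{t-1}\circ\dots\circ f_0,\qquad F=f^8 .
\end{equation}
Since $B_8\cdots B_1=I$, the map $F$ is a product of conjugates of the $g_t$ by linear symplectic maps. Thus $F$ is Hamiltonian whenever the $g_t$ are.

\begin{rem}[Time reversal]\label{rem:rev}
The map $B_0^{-1}F^{-1}B_0$ is obtained by \eqref{eq:F} from $\bar B_t=B_{-t}^{-1}$ and $\bar g_t=g_{-t-1}^{-1}$. We call this the \emph{reversed system}. After the relabelling $s\mapsto-s$, it differs from the original only in the signs of the $N_t$ and of the functions $H_t$ below. These signs play no role in our proofs.
\end{rem}

\subsection{Invariant cones}
The form $d\eta_j$ on a torus is not exact. The next lemma approximates all these forms by exact ones on each of three sets, where every point lies in at least two of the sets.

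\begin{lem}\label{lem:lusin}
For every $\delta>0$ there are smooth functions $a_k:\bT^7\to[0,1]$ and $W_{jk}:\bT^7\to\bR$, $1\le j\le7$, $1\le k\le3$, such that at each point at least two of the $a_k$ equal $1$, and
\[
\abs{dW_{jk}-d\eta_j}\le\delta\quad\text{on }\operatorname{supp}a_k .
\]
\end{lem}

\begin{proof}
Fix a smooth $1$-periodic function $\psi(s)$ of mean $1$ which vanishes near the zeros of $\sin2\pi s$. Starting from $\varphi_0=0$, we define $\varphi_j=\varphi_{j-1}+\epsilon_j\cos(2\pi m_j\eta_j)$ as follows. Given $\varphi_{j-1}$ and $\epsilon_j>0$, let $G,U$ be periodic functions of $\eta_j$ with
\[
G'=1-\psi(m_j\eta_j),\qquad U=\frac{\psi(m_j\eta_j)}{2\pi\epsilon_jm_j\sin(2\pi m_j\eta_j)} .
\]
For any real number $l$, the function $W=G-(\varphi_j-l)U$ satisfies
\[
dW=d\eta_j-U\,d\varphi_{j-1}-(\varphi_j-l)\,dU .
\]
Choose the integer $m_j$ so large that $\abs{U\,d\varphi_{j-1}}\le\delta/2$, and then $\theta_j>0$ with $\theta_j\abs{dU}\le\delta/2$. Then $\abs{dW-d\eta_j}\le\delta$ where $\abs{\varphi_j-l}\le\theta_j$. We take $\epsilon_1=1$ and $\epsilon_i=\min_{j<i}\theta_j/14$ for $i>1$.

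Put $\varphi=\varphi_7$ and $\theta=\min_j\theta_j/2$. Since $\abs{\varphi-\varphi_j}\le\theta_j/2$, each $d\eta_j$ is $\delta$-close to an exact form on each set $\{\abs{\varphi-l}\le\theta\}$.

Let $\alpha_k:\bR/\bZ\to[0,1]$ be smooth, vanish near $k/3$, and equal $1$ at distance at least $1/10$ from $k/3$. Set $a_k=\alpha_k(\varphi/\theta)$. The support of $a_k$ is contained in finitely many disjoint compact sets $\varphi^{-1}(J)$, where each $J$ is an interval of length less than $\theta$. We obtain $W_{jk}$ by gluing the corresponding functions $W$ with cutoffs equal to $1$ near these sets.
\end{proof}

Fix seven disjoint open arcs $I_j\subset\bT^1$ and nondegenerate closed arcs $J_j\subset I_j$. Let $h_j:\bT^1\to\bR$ be smooth with $h_j'=1$ outside $J_j$. Let $b_j:\bT^3\to[0,1]$ be smooth, vanish if some coordinate lies in $J_j$, and equal $1$ if no coordinate lies in $I_j$. For $\xi,\xi'\in\bT^3$ and $1\le k\le3$ define
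\[
q_k(\xi,\xi')=\big(b_j(\xi')\,h_j'(\xi_k)\big)_{1\le j\le7}\in\bR^7,
\]
and let $C_1$ be a bound for all $\abs{q_k}$. If $b_j(\xi)\ne0$, then $h_j'(\xi_k)=1$ for every $k$. Moreover, the six coordinates of $\xi,\xi'$ meet at most six of the arcs $I_j$. Therefore, for all $k,l$,
\begin{equation}\label{eq:pair}
\langle q_l(\xi',\xi),q_k(\xi,\xi')\rangle=\sum_jb_j(\xi)b_j(\xi')\ge1 .
\end{equation}
If $n_2>7$, functions on $\bT^7$ are regarded as functions of the first seven coordinates of $y^2$, and vectors of $\bR^7$ are completed by zeros.

Of the blocks $t,t+1$, one is odd and one is even. Call their $y$-coordinates $\xi$ and $\eta$ respectively. Call $\xi'$ and $\eta'$ the $y$-coordinates of the other odd block and the other even block. Define
\begin{equation}\label{eq:H}
H_t(y)=\sum_{j,k}a_k(\eta')\,b_j(\xi')\,h_j(\xi_k)\,W_{jk}(\eta),\qquad
g_t^0(x,y)=(x+\nabla H_t(y),y).
\end{equation}
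The maps $g^0_t$ are Hamiltonian and do not depend on $K$.

For even $t$, write a tangent vector as $w=u+w'$, where $u$ is its $y^t$-component. Put $q_k=q_k(y^{t+1},y^{t+3})$ and $\lambda=\langle q_1,u\rangle$. For $\varpi>0$ let $\cC_t(z)$ be the cone given by
\begin{equation}\label{eq:cone}
\abs{\langle q_k,u\rangle-\lambda}\le\lambda/2\quad(k=2,3),\qquad \abs u\le2C_1\lambda,\qquad\abs{w'}\le\varpi\lambda .
\end{equation}
It is closed and convex and contains no line. By \eqref{eq:pair} it has nonempty interior.

\begin{prop}\label{prop:cone}
One can choose $\delta,\varpi$ and a $C^1$-neighbourhood of $g^0$ so that the following holds for all $g$ in that neighbourhood, all large $K$ and all even $t$. The derivative of $f_{t+1}\circ f_t$ maps $\cC_t\setminus\{0\}$ into $\pm\operatorname{int}\cC_{t+2}$, and expands the vectors of $\cC_t$ by at least $cK^2$.
\end{prop}

\begin{proof}
First let $g=g^0$. Write $(y^t,y^{t+1},y^{t+2},y^{t+3})=(\eta,\xi,\zeta,\xi')$ at the initial point. Among these coordinates $f_t$ changes only $\xi$, say to $\hat\xi$, and $f_{t+1}$ changes only $\zeta$. The relevant functions are
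\begin{align*}
H_t&=\sum a_k(\zeta)b_j(\xi')h_j(\xi_k)W_{jk}(\eta),\\
H_{t+1}&=\sum a_k(\eta)b_j(\xi')h_j(\hat\xi_k)W_{jk}(\zeta).
\end{align*}
Up to sign and an error $O(K^{-1/2})$, the matrix $K^{-1}B_{t+1}$ places the $x^{t+1}$-component of a vector in the position $y^{t+1}$ and discards the rest. Hence, for $w\in\cC_t$,
\[
\pm K^{-2}D(f_{t+1}f_t)w=\hat u+O_\delta(\varpi+K^{-1/2})\lambda,\qquad
\hat u=(\partial_\zeta\partial_{\hat\xi}H_{t+1})(\partial_\xi\partial_\eta H_t)u,
\]
where $\hat u$ points in the $y^{t+2}$-directions and the constant in $O_\delta$ depends on $\delta$.

In this matrix product, the $k$-th coordinate of the intermediate block contributes a term carrying the factor $\alpha_k=a_k(\eta)a_k(\zeta)$. When $\alpha_k\neq0$, Lemma~\ref{lem:lusin} controls both $dW_{jk}(\eta)$ and $dW_{jk}(\zeta)$. Thus
\[
\hat u=u_0+O(\delta)\lambda,\qquad u_0=\sum_k\alpha_k\langle q_k(\xi,\xi'),u\rangle\,q_k(\hat\xi,\xi'),
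\]
and here the implied constant depends only on $C_1$.

At least one $\alpha_k$ equals $1$, so $S=\sum_k\alpha_k\langle q_k(\xi,\xi'),u\rangle$ is at least $\lambda/2$. All its terms are nonnegative, so $\abs{u_0}\le C_1S$. The cone at the image point is defined by the vectors $q_l(\xi',\hat\xi)$. By \eqref{eq:pair}, their scalar products with $u_0$ are all equal and are at least $S$. Therefore $u_0$ satisfies the first two conditions in \eqref{eq:cone} with a margin that is a fixed multiple of $\lambda$, independent of $\delta$.

Choose $\delta$, and then $\varpi$, so that the errors use at most half of this margin. The components of $K^{-2}D(f_{t+1}f_t)w$ outside the $y^{t+2}$-directions are $O_\delta(K^{-1/2})\lambda$, by the form of $B_{t+2}$. So the third condition also holds strictly for large $K$, and the expansion bound follows from $S\ge\lambda/2$.

For $g$ close to $g^0$, let $\hat\xi$ still denote the actual value of $y^{t+1}$ after $f_t$. The coordinates that were unchanged above now change by small amounts, independently of $K$. The derivatives $Dg_t$ also change by small amounts. The same estimates then follow by uniform continuity.
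\end{proof}

\subsection{A nondegeneracy condition}
Represent a Lagrangian plane $L$ by a unit $n$-vector $v\in\bigwedge^n\bR^{2n}$, which is unique up to sign. Define
\[
\Delta_t(z,v)=\textstyle\bigwedge^n\big(\pi_{t+1}D_zg_t\big)v\ \in\ \bigwedge^n\cL_{t+1}^\perp\cong\bR .
\]
We also write $\abs{\Delta_t(z,L)}$ for its absolute value. It is nonzero exactly when $D_zg_tL$ is transverse to $\cL_{t+1}$.

\begin{lem}\label{lem:nondeg}
Arbitrarily $C^1$-close to $g^0$ there is a tuple $g^*$ of real-analytic Hamiltonian diffeomorphisms with the following property, which also holds for the reversed system. There are $r_0\ge1$ and $c>0$ such that, for all $t,z,v$ and all unit vectors $e$,
\begin{equation}\label{eq:T}
\max_{0\le j\le r_0}\Big|\frac{d^j}{ds^j}\Delta_t(z+se,v)\Big|_{s=0}\Big|\ge c .
\end{equation}
\end{lem}

\begin{proof}
Fix $t$ and a small closed cap $\mathcal N$ in the unit sphere. Consider the following property of $g_t$: for all $z,v$ and $e\in\mathcal N$, the function $s\mapsto\Delta_t(z+se,v)$ does not vanish identically on $[0,1]$. By compactness this property is $C^1$-open. We show that it is $C^1$-dense among Hamiltonian diffeomorphisms.

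Choose integer covectors $\ell_1,\dots,\ell_d$, positive on $\mathcal N$, whose squares form a basis of the quadratic forms. Let $X_i$ be the Hamiltonian vector of $\ell_i$. For small $\tau>0$ and a large integer $m$, consider the Hamiltonian maps
\[
S_i(z)=z+\frac{\tau}{2\pi m^i}\sin\big(2\pi m^i\ell_i(z)\big)X_i,\qquad S=S_1\circ\dots\circ S_d .
\]
The $C^1$-distance from $S$ to the identity is $O(\tau)$. As $m\to\infty$, the map $S$ tends uniformly to the identity. Since the higher frequencies are applied first,
\[
D_zS=\prod_{i=1}^d\Big(I+\tau\cos\big(2\pi m^i\ell_i(z)\big)X_i\otimes\ell_i\Big)+o(1).
\]
When $s$ ranges over $[0,m^{-1/2}]$, the points $(m^i\ell_i(z+se))_i$ are $o(1)$-dense in $\bT^d$, uniformly in $z$ and $e\in\mathcal N$. To see this, adjust the phases one after the other in increasing order of frequency.

When the cosines range over $[-1,1]^d$, the product above covers a neighbourhood of $I$ in $\mathrm{Sp}(2n,\bR)$. For each $z$ and $L$, some matrix $A$ in this neighbourhood makes $D_zg_tAL$ transverse to $\cL_{t+1}$. By compactness, the transversality can be taken uniform. Hence $g_t\circ S$ has the required property for large $m$.

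Inversion is a homeomorphism for the $C^1$ topology, so the corresponding property of $g_t^{-1}$ is also open and dense. We intersect these open dense sets over the eight values of $t$ and over finitely many caps covering the sphere. Approximating the generating Hamiltonians by trigonometric polynomials, we find a real-analytic tuple in the intersection. For this tuple each function $s\mapsto\Delta_t(z+se,v)$ is analytic and not identically zero, so it has a nonzero derivative of some order at $0$. Compactness gives \eqref{eq:T}.
\end{proof}

Fix such a $g^*$ in the neighbourhood given by Proposition~\ref{prop:cone} for both time directions. Set
\begin{equation}\label{eq:const}
\kappa=\frac1{5r_0},\qquad p=\frac\kappa{12},\qquad\epsilon=\frac p{10},
\end{equation}
and fix an integer $r>\max\{r_0+1,4n/\epsilon\}$. Let $\cG$ be a small $C^{r+1}$-neighbourhood of $g^*$ among tuples of $C^\infty$ symplectic diffeomorphisms. We choose it so that Proposition~\ref{prop:cone} and \eqref{eq:T} hold uniformly on $\cG$, in both time directions. From now on $g\in\cG$ and $K$ is large.

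Condition \eqref{eq:T} has the following standard consequence. For small $\theta>0$,
\begin{equation}\label{eq:sub}
\begin{gathered}
\{s\in[0,1]:\abs{\Delta_t(z+se,v)}\le\theta\}\\
\text{is covered by at most $C$ intervals of length $C\theta^{1/r_0}$.}
\end{gathered}
\end{equation}
Indeed, $[0,1]$ splits into boundedly many intervals, on each of which one derivative of order at most $r_0$ is bounded away from zero. On each of them one applies van der Corput's sublevel estimate and Rolle's theorem.

\section{Recovery of hyperbolicity}\label{sec:growth}
\subsection{Unstable curves}
For odd $t$ put $\cC_t=Df_{t-1}\cC_{t-1}$. We have $\norm{Df_t},\norm{D^2f_t}\le CK$. By Proposition~\ref{prop:cone}, each $f_t$ therefore expands the vectors of $\cC_t$ by a factor between $cK$ and $CK$. If a curve tangent to $\pm\cC_t$ has curvature at most $b$, its image has curvature at most $C(1+b)/K$.

A \emph{$u$-curve at time $t$} is a compact smooth immersed arc tangent to $\pm\cC_t$ with curvature at most $1$. Images of $u$-curves are $u$-curves. The logarithm of the stretching factor of $f_t$ is $C$-Lipschitz along a $u$-curve. Summing a geometric series, we see that $f^t$ has distortion at most $C$ on any $u$-curve whose image has length at most $1$.

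The strict invariance of the cones gives a dominated splitting for $F$ whose strongest bundle is a line contained in $\pm\cC_0$, see \cite{Ru}. Thus $\lambda_1$ is simple, and larger than $1$, for every ergodic measure. This line field is tangent to the strong unstable foliation, whose leaves are smooth and have uniformly bounded curvature \cite{HPS}. By invariance and the curvature estimate above, their compact arcs are $u$-curves at time $0$.

A \emph{framed curve} is a $u$-curve together with a smooth field of Lagrangian planes along it. The maps $f_t$ transport the planes by their derivatives.

\begin{lem}\label{lem:good}
Suppose that $\abs{\Delta_t(z,L)}\ge K^{-1/4}$. Then $D_zf_t$ expands every vector of $L$ by at least $K^{1/5}$, and $D_zf_tL$ is a graph over $\cL_{t+1}$ of slope at most $2K^{-1/2}$.
\end{lem}

\begin{proof}
Let $w\in L$ and $\tilde w=D_zg_tw$. All singular values of $\pi_{t+1}D_zg_t|_L$ are at most $C$, so $\abs{\pi_{t+1}\tilde w}\ge cK^{-1/4}\abs w$. By \eqref{eq:N}, $\abs{N_{t+1}\tilde w}\ge cK^{1/4}\abs w$. The $\cL_{t+1}$-component of $D_zf_tw=\tilde w+N_{t+1}\tilde w$ thus has norm at least $\frac12\abs{N_{t+1}\tilde w}$. Its orthogonal component has norm $\abs{\pi_{t+1}\tilde w}\le K^{-1/2}\abs{N_{t+1}\tilde w}$.
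\end{proof}

To apply \eqref{eq:sub} we cut framed curves into arcs on which the plane is almost constant.

\begin{defin}
A \emph{piece} is a framed curve admitting a surjective, not necessarily monotone, parametrization by $[0,1]$ in which the position $\gamma$ and the unit $n$-vector $v$ of the plane are $C^r$ and satisfy
\begin{gather*}
\abs{\gamma'}\le1,\qquad\abs{\gamma^{(j)}}\le K^{-1/3}\quad(2\le j\le r),\\
\abs{v^{(j)}}\le K^{-1/3}\quad(1\le j\le r).
\end{gather*}
\end{defin}

A piece has length at most $1$, and its subarcs are pieces. Every framed curve splits into finitely many pieces.

\begin{lem}\label{lem:cut}
Let $I$ be a piece at time $t$ of length $\ell$, and put $\varrho=\ell+K^{-1/3}$.
\begin{enumerate}
\item We have $\abs{\Delta_t}\ge K^{-1/4}$ on $I$ outside at most $C$ subarcs of total length at most $K^{-\kappa}$.
\item The framed curve $f_t(I)$ splits into at most $K^{1+\epsilon}\varrho$ pieces, each coming either from the subarcs in \textup{(1)} or from the closure of their complement.
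\end{enumerate}
\end{lem}

\begin{proof}
(1) If $\gamma'(0)=0$, then $\ell\le K^{-1/3}$ and we take all of $I$. Otherwise note that
\[
\abs{\gamma(s)-\gamma(0)-s\gamma'(0)}\le K^{-1/3},\qquad\abs{v(s)-v(0)}\le K^{-1/3}.
\]
So $\abs{\Delta_t(\gamma(s),v(s))}<K^{-1/4}$ implies $\abs{\Delta_t(\gamma(0)+s\gamma'(0),v(0))}\le2K^{-1/4}$. By \eqref{eq:sub}, these parameters lie in at most $C$ intervals, each giving an arc of length at most $CK^{-1/(4r_0)}+K^{-1/3}$.

(2) The mean of $\gamma'$ has norm at most $\ell$, and its oscillation is at most $K^{-1/3}$. Hence all derivatives of $\gamma$ of orders $1,\dots,r$ are at most $\varrho$. The image plane is represented by $w/\abs w$, where
\[
w(s)=\textstyle\bigwedge^n\big(D_{\gamma(s)}f_t\big)v(s).
\]
We have $\abs w\ge cK^{-n}$, while $w$ and its first $r$ derivatives are at most $CK^n$.

Apply (A) to $2^{-i}w$ for each of the $O(\log K)$ integers $i$ such that the set $\{\frac12\le\abs{2^{-i}w}\le1\}$ is nonempty. Divide the domain of each resulting map into four equal parts, and keep the parts whose images meet this set. On them $\frac14\le\abs{2^{-i}w}\le\frac54$. We obtain at most $CK^{2n/r}\log K$ maps $\theta$ whose images cover $[0,1]$. For each of them the derivatives of orders $1,\dots,r$ of $(w/\abs w)\circ\theta$ are at most $C$, and those of $f_t\circ\gamma\circ\theta$ are at most $CK\varrho$.

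Now divide each domain into $\lceil CK\varrho\rceil\ge K^{2/3}$ equal parts and rescale. This yields pieces covering $f_t(I)$. Shrink them to have disjoint interiors, and cut them at the images of the endpoints of the subarcs in (1). By the choice of $r$, their number is at most $K^{1+\epsilon}\varrho$.
\end{proof}

We call the pieces in (2) the \emph{children} of $I$. A child is \emph{bad} if it comes from the subarcs in (1), and \emph{good} otherwise.

\subsection{The drift estimate}
Start with a framed curve $I_0$ at time $0$, split it into pieces, and apply Lemma~\ref{lem:cut} repeatedly. We assign to each piece a \emph{deficit} $d\in\frac1{10}\bZ_{\ge0}$. Initially $d=0$. If a piece has deficit $d$, its good children have deficit $\max\{0,d-\frac1{10}\}$ and its bad children have deficit $d+3$.

For a point of $I_0$, let $L_t$ be its transported plane at time $t$, and define
\[
\Gamma_t=\max_{0\le j\le t}K^{j/10}\,\norm{D(f_{t-1}\circ\dots\circ f_{t-j})^{-1}|_{L_t}} .
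\]
Lemma~\ref{lem:good}, the bound $\norm{Df_t^{-1}}\le K^2$ and induction show that $\Gamma_t\le K^d$, where $d$ is the deficit of the piece containing the point at time $t$.

Give $I_0$ its normalized arclength, and let $\mathcal F_t$ be the partition of $I_0$ into the preimages of the pieces at time $t$. On the preimage of a piece of length $\ell$ and deficit $d$, set
\[
V_t=\ell^{-1/2}K^{pd}.
\]
Since $\ell\le1$, we have $V_t\ge\Gamma_t^{\,p}$.

\begin{lem}\label{lem:drift}
$\mathbb E(V_{t+1}\mid\mathcal F_t)\le\frac12V_t+K$.
\end{lem}

\begin{proof}
Fix a piece of length $\ell$ and deficit $d$. By bounded distortion, a child of length $\ell'$ has conditional probability at most $C\ell'/(K\ell)$. Consider a family of children whose preimages in the piece have total length $\ell_*$. Their lengths add up to at most $CK\ell_*$. By Cauchy--Schwarz and Lemma~\ref{lem:cut},
\[
\sum\frac{C\ell'}{K\ell}(\ell')^{-1/2}\le\frac{C}{K\ell}\big(K^{1+\epsilon}\varrho\cdot K\ell_*\big)^{1/2}
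=CK^{\epsilon/2}\ell^{-1/2}\Big(\frac{\varrho\,\ell_*}{\ell}\Big)^{1/2}.
\]

For the bad children, $\varrho\ell_*/\ell\le\ell_*+K^{-1/3}\le2K^{-\kappa}$. They contribute at most $CK^{\epsilon/2-\kappa/2+3p}V_t$.

For the good children we use $\ell_*\le\ell$. If $d>0$, they contribute at most $CK^{\epsilon/2-p/10}V_t$. If $d=0$, they contribute at most
\[
CK^{\epsilon/2}(\varrho/\ell)^{1/2}\le CK^{\epsilon/2}+CK^{\epsilon/2-1/6}V_t .
\]
By \eqref{eq:const}, all the powers of $K$ multiplying $V_t$ are negative.
\end{proof}

Now take the initial plane to be $\cL_0$ at every point. Then $\Gamma_t$ is a continuous function on $M$.

\begin{lem}\label{lem:dim}
For every $\vartheta\in(0,1)$ there are $R,\beta>0$, depending also on $K$, with the following property. Let $Z$ be the set of $z\in M$ for which $\{t:\Gamma_t(z)>R\}$ has upper density greater than $\vartheta$. Then $Z$ meets every $u$-curve at time $0$ in a set of Hausdorff dimension at most $1-\beta$.
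\end{lem}

\begin{proof}
Put $Q=R^p$ and $\mathsf N_t=\#\{i<t:V_i\ge Q\}$. By Lemma~\ref{lem:drift},
\[
\mathbb E(V_{t+1}+Q\mid\mathcal F_t)\le(1+K/Q)\big(\tfrac12V_t+Q\big).
\]
The last factor is at most $V_t+Q$, and it is at most $\frac34(V_t+Q)$ when $V_t\ge Q$. Hence
\[
(V_t+Q)(1+K/Q)^{-t}(4/3)^{\mathsf N_t}
\]
is a supermartingale. Since $\log\frac43>\frac14$, for large $R$ we obtain
\[
\mathbb P(\mathsf N_t\ge\vartheta t)\le C(I_0)\,e^{-\vartheta t/4}.
\]
This event is a union of at most $C(I_0)K^{2t}$ arcs $J\in\mathcal F_t$. By H\"older's inequality they satisfy
\[
\sum\abs J^{1-\beta}\le C(I_0)K^{2\beta t}e^{-(1-\beta)\vartheta t/4}.
\]
For small $\beta$, independent of $I_0$, this is summable in $t$. Every point of $Z\cap I_0$ belongs to infinitely many of these events, which proves the dimension bound.
\end{proof}

\subsection{Measures with \texorpdfstring{$P(\nu)$}{P} close to zero}
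Put $\chi_0=\frac45\log K$. At a hyperbolic point define
\[
\Gamma(z)=\sup_{j\ge0}e^{\chi_0j}\norm{DF^{-j}|_{E^+(z)}}\in[1,\infty].
\]

\begin{prop}\label{prop:tight}
Let $0<\vartheta<1/8$, and let $R,\beta$ be as in Lemma~\ref{lem:dim}. Every ergodic measure $\nu$ of $F$ with $P(\nu)>-\beta$ is hyperbolic and satisfies $\nu(\Gamma>2R)\le8\vartheta$.
\end{prop}

\begin{proof}
By (B) and $\lambda_1>1$, we have $d^u(\nu)>1-\beta$. The conditional measures of $\nu$ on strong unstable leaves therefore give no mass to sets of dimension at most $1-\beta$. Hence $\nu(Z)=0$. For $\nu$-almost every $z$, the set of integers $m$ with $\Gamma_{8m}(z)\le R$ thus has lower density at least $1-8\vartheta>0$.

At these times $D_zF^m$ expands every vector of $\cL_0$ by at least $e^{\chi_0m}/R$. So $\cL_0$ meets trivially the sum of the Oseledets spaces with nonpositive exponent, and at least $n$ exponents are positive. The Lyapunov spectrum of a symplectic map is symmetric, so $\nu$ is hyperbolic and $\cL_0$ is transverse to $E^-(z)$. It follows that the distance between $D_zF^m\cL_0$ and $E^+(F^mz)$ tends to zero.

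Fix $J$. For all large $m$ in the above set we then have
\[
\max_{0\le j\le J}e^{\chi_0j}\norm{DF^{-j}|_{E^+(F^mz)}}\le2R .
\]
Apply Birkhoff's theorem and let $J\to\infty$.
\end{proof}

In particular, almost every ergodic component of $\mu$ is hyperbolic.

\section{Ergodicity}\label{sec:erg}
A \emph{plaque} at time $t$, with centre $z$ and radius $\rho$, is the immersed disc in $M$ given by
\[
\{z+u+\psi(u):u\in\cL_t,\ \abs u<\rho\},
\]
where $\psi$ is $C^1$ with values in $\cL_t^\perp$, $\psi(0)=0$ and $\norm{D\psi}\le K^{-1/3}$. A plaque of radius $n$ is called \emph{full}. As $K\to\infty$, a full plaque approaches the whole torus $z+T_t$.

\begin{lem}\label{lem:plaque}
For every $c_1>0$ there are $\rho_1,K_1>0$ such that the following holds for $K\ge K_1$. Let $\Pi$ be a plaque at time $t$ with centre $z$ and radius $\rho\le\rho_1$, and suppose that $\abs{\Delta_t(z,\cL_t)}\ge c_1$. Then $f_t(\Pi)$ contains a plaque at time $t+1$ with centre $f_t(z)$ and radius $K^{1/3}\rho$.
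\end{lem}

\begin{proof}
In this proof constants may depend on $c_1$. Put $G(u)=g_t(z+u+\psi(u))-g_t(z)$ and $A=\pi_{t+1}D_zg_t|_{\cL_t}$. Then $\norm{A^{-1}}\le C$. For small $\rho_1$ and large $K$ we have $\norm{A^{-1}\pi_{t+1}DG-I}\le\frac14$.

The image is parametrized by $f_t(z)+G+N_{t+1}G$. By \eqref{eq:N}, $\norm{(N_{t+1}A)^{-1}}\le CK^{-1/2}$. Hence the $\cL_{t+1}$-component of $G+N_{t+1}G$ is $N_{t+1}A$ composed with a map whose derivative is within $\frac12$ of the identity. It is injective and covers a ball of radius $c\sqrt K\rho$, and its inverse has derivative $O(K^{-1/2})$. The orthogonal component $\pi_{t+1}G$ has bounded derivative. Thus the image contains a graph over this ball with slope $O(K^{-1/2})$.
\end{proof}

\begin{lem}\label{lem:large}
If $z$ is a hyperbolic point of $F$, then $F^mW^+(z)$ contains a full plaque at time $0$ for every sufficiently large $m$.
\end{lem}

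\begin{proof}
The smooth manifold $W^+(z)$ is Lagrangian, because it has dimension $n$ and its tangent vectors are contracted in the past. It contains a strong unstable arc, which we frame by $TW^+(z)$.

A piece of length $\ell\le K^{-\kappa/2}$ has a child of length at least $cK\ell/(K^{1+\epsilon}\varrho)\ge2\ell$. Hence some descendant has length greater than $K^{-\kappa/2}$. By Lemma~\ref{lem:cut}(1), it contains an arc of length $K^{-\kappa}$ on which $\abs{\Delta_t}\ge K^{-1/4}$.

Call a framed curve at time $t$ \emph{flat} if it has length $1$, curvature at most $C/K$, and planes of slope at most $2K^{-1/2}$ over $\cL_t$. By Lemma~\ref{lem:good}, the image of the arc just found contains a flat curve.

A flat curve is $O(1/K)$-close to a unit segment. By \eqref{eq:sub}, it has a closed subarc of length $c_1$ on which $\abs{\Delta_t(\cdot,\cL_t)}\ge c_1$, where $c_1>0$ is independent of $K$. Lemma~\ref{lem:good} applies to the planes along this subarc, so its image again contains a flat curve.

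Taking the intersection of the resulting nested arcs, we find a point $\tilde z\in W^+(z)$ and a time $t_1$ such that $\abs{\Delta_t(f^t\tilde z,\cL_t)}\ge c_1$ for all $t\ge t_1$. Moreover, $f^{t_1}W^+(z)$ contains a small plaque centred at $f^{t_1}\tilde z$. Repeated use of Lemma~\ref{lem:plaque} concludes the proof.
\end{proof}

\begin{lem}\label{lem:cross}
Let $K$ be large. For any two full plaques $\Pi,\Pi'$ at time $0$, the disc $g_7f^7(\Pi)$ has a transverse intersection with $\Pi'$.
\end{lem}

\begin{proof}
Suppose that there are counterexamples with $K\to\infty$. Passing to a subsequence, the centres converge to points $z,z'$, and the tuples converge in $C^r$ to a tuple, again denoted $g$. The limit satisfies \eqref{eq:T} in both time directions. Note that $T_8=T_0$.

Apply \eqref{eq:T} for $g_7^{-1}$ along a line in $z'+T_8$. We find a point $z_*$ such that $g_7(z_*+T_7)$ meets $z'+T_8$ transversally at $g_7(z_*)$. A transverse intersection persists when $z_*$ is replaced by any nearby point.

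Consider chains
\[
z_0=z+\tau_0,\qquad z_{t+1}=g_t(z_t)+\tau_{t+1}\quad(0\le t\le6),\qquad\tau_t\in\cL_t .
\]
The $g_t$ are homotopic to the identity. In the universal cover, $z_7$ is therefore $\sum_t\tau_t$ plus a bounded continuous function of the $\tau_t$. The $\cL_t$ span $\bR^{2n}$, so Brouwer's theorem gives a chain with $z_7=z_*$. By \eqref{eq:T}, we can perturb $\tau_0,\dots,\tau_6$ in succession so that $\Delta_t(z_t,\cL_t)\ne0$ for $0\le t\le6$, while $z_7$ stays close to $z_*$.

We claim that, along the sequence, $f^t(\Pi)$ contains full plaques approaching $z_t+T_t$, for $0\le t\le7$. This is clear for $t=0$. If it holds for $t$, these plaques contain plaques of a fixed small radius whose centres tend to $z_t$. By Lemma~\ref{lem:plaque} their images contain full plaques. Since $B_{t+1}$ preserves each coset of $T_{t+1}$, these approach $g_t(z_t)+T_{t+1}=z_{t+1}+T_{t+1}$.

The slopes of all the plaques tend to zero. So for large $K$ the disc $g_7f^7(\Pi)$ meets $\Pi'$ transversally, a contradiction.
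\end{proof}

\begin{prop}\label{prop:bern}
The measure $\mu$ is hyperbolic and Bernoulli for $F$.
\end{prop}

\begin{proof}
Let $z,z'$ be hyperbolic points. By Lemma~\ref{lem:large}, $F^iW^+(z)$ contains a full plaque $\Pi$ for all large $i$. By the same lemma for the reversed system (Remark~\ref{rem:rev}), $B_0^{-1}F^{-j}W^-(z')$ contains a full plaque $\Pi'$ for all large $j$. Since $F=B_0g_7f^7$, Lemma~\ref{lem:cross} shows that $F^mW^+(z)$ has a transverse intersection with $W^-(z')$ for \emph{all} sufficiently large $m$.

By Proposition~\ref{prop:tight}, almost every point is hyperbolic. By Katok's theorem \cite{K80} there is a hyperbolic periodic point. Fix $k\ge1$, let one of $z,z'$ be this periodic point, and take $m$ divisible by $k$ and by its period. Then (C) applies to $F^k$. Thus all powers of $F$ are ergodic. By Pesin's spectral decomposition \cite{Pe}, a smooth hyperbolic measure with this property is Bernoulli.
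\end{proof}

\section{Mixing rates}\label{sec:mix}
We now fix $K$ so large that all the preceding results hold for every $g\in\cG$. In this section constants may depend on $F$ and $\varepsilon$.

\begin{prop}\label{prop:spr}
For every $0<\varepsilon\le\chi_0/4$ there are a Borel $(\chi_0/2,2\varepsilon)$-Pesin block $\Lambda$ and $\beta>0$ satisfying \eqref{eq:spr}.
\end{prop}

\begin{proof}
Define $A$ by $e^A=e^{\chi_0}\max\norm{DF^{\pm1}}$. The definition of $\Gamma$ gives $\Gamma(F^{\pm1}z)\le e^A\Gamma(z)$. Put $\theta=\varepsilon/A<1$, and apply Proposition~\ref{prop:tight} with $\vartheta=\theta/32$ to obtain $R$ and $\beta$. Let $\Lambda$ be the set of hyperbolic points such that
\begin{equation}\label{eq:temp}
\Gamma(F^mz)\le2Re^{\varepsilon(\abs m+1)}\qquad\text{for all }m\in\bZ .
\end{equation}

\emph{The measure of $\Lambda$.} Let $\nu$ be ergodic with $P(\nu)>-\beta$. Then $\nu(\Gamma>2R)\le\theta/4$. By the maximal ergodic theorem, on a set of $\nu$-measure at least $\frac12$ all forward and all backward Birkhoff averages of the indicator of $\{\Gamma>2R\}$ are at most $\theta$. For a point of this set and any $m$, there is a time within $\theta(\abs m+1)$ of $m$ at which $\Gamma\le2R$. This implies \eqref{eq:temp}, so $\nu(\Lambda)\ge\frac12$.

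\emph{The Pesin estimates.} The estimate on $E^+$ follows directly from \eqref{eq:temp}. For the one on $E^-$, take $z\in\Lambda$ and a unit vector $w\in E^-(F^mz)$. Write $DF^jw=w_j^\parallel+w_j^\perp$, with $w_j^\parallel\in E^+(F^{m+j}z)$ and $w_j^\perp$ orthogonal to that plane. The plane is Lagrangian, so taking the maximum over its unit vectors $e$ gives
\[
\abs{w_j^\perp}=\max_e\omega(DF^jw,e)=\max_e\omega(w,DF^{-j}e)\le Ce^{\varepsilon\abs m}e^{-(\chi_0-\varepsilon)j}.
\]
Furthermore $w_{j+1}^\parallel=DFw_j^\parallel+(DFw_j^\perp)^\parallel$, and $w_j^\parallel\to0$. Solving this recursion from the future, we get
\[
w_j^\parallel=-\sum_{i\ge j}DF^{-(i+1-j)}(DFw_i^\perp)^\parallel .
\]
By \eqref{eq:temp},
\[
\abs{w_j^\parallel}\le C\sum_{i\ge j}e^{\varepsilon(\abs m+i)}e^{-\chi_0(i-j)}\abs{w_i^\perp}
\le Ce^{2\varepsilon\abs m}e^{-(\chi_0-2\varepsilon)j}.
\]
Since $\chi_0-2\varepsilon\ge\chi_0/2$, the set $\Lambda$ is a $(\chi_0/2,2\varepsilon)$-Pesin block.
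\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A $(\chi,\varepsilon)$-Pesin block is also one for every larger $\varepsilon$. Hence Propositions~\ref{prop:bern} and~\ref{prop:spr}, together with (D), give all three conclusions for every map \eqref{eq:F} with $g\in\cG$.

Let $F_*$ be the map associated with $g^*$. It is real-analytic and Hamiltonian. Any smooth symplectic diffeomorphism $F$ is of the form \eqref{eq:F}, with $g_t=g^*_t$ for $0\le t\le6$ and
\[
g_7=B_8^{-1}\circ F\circ F_*^{-1}\circ B_8\circ g_7^* .
\]
If $F$ is sufficiently $C^{r+1}$-close to $F_*$, this tuple belongs to $\cG$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:flow}]
After a reparametrization of time, $F_*$ is the time-one map of a smooth $1$-periodic Hamiltonian. Theorem~\ref{thm:main} applies to the time-one map $F$ of every nearby Hamiltonian. For $m=\lfloor t\rfloor$ we have $\phi^t=\phi^{t-m}\circ F^m$, and $\phi^{t-m}$ is bounded in $C^1$. So correlations of $C^1$ functions under $\phi^t$ decay like $\theta_1^t$.

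Let $\rho$ and a test function $\Psi$ have $H^1$-norm at most $1$, with $\int\rho\,d\mu=0$. Truncate both to Fourier modes of size at most $Q$. The errors are $O(Q^{-1})$ in $L^2$, and the truncations are $O(Q^{n+1})$ in $C^1$. Therefore
\[
\Big|\int\rho\cdot\Psi\circ\phi^t\,d\mu\Big|\le C\big(Q^{-1}+Q^{2n+2}\theta_1^t\big).
\]
Choosing $Q=\theta_1^{-t/(2n+3)}$ and taking the supremum over $\Psi$ proves the claim.
\end{proof}

\end{document}
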